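\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem*{mainconj}{Conjecture}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}

\def\bF{{\mathbb{F}}}
\def\bG{{\mathbb{G}}}
\def\bP{{\mathbb{P}}}
\def\bQ{{\mathbb{Q}}}
\def\bZ{{\mathbb{Z}}}
\def\cO{{\mathcal{O}}}
\def\cP{{\mathcal{P}}}
\def\sm{{\mathrm{sm}}}

\begin{document}

\title[Weak weak approximation on K3 surfaces]{Many K3 surfaces over $\bQ$ satisfy weak weak approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
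We construct K3 surfaces $X$ over $\bQ$ whose rational points are dense in $\prod_{p>p_0}X(\bQ_p)$, as predicted by Skorobogatov's conjecture. No K3 surface over $\bQ$ was known to have $p$-adically dense rational points for all large $p$, even one prime at a time. Our examples are Zariski dense in an eight-dimensional family, and on each of them a single orbit of the automorphism group is already dense. The main step applies to every K3 surface over $\bQ$ with two non-isotrivial elliptic fibrations of rank at least seven with irreducible fibers. Modulo every large prime, the group generated by the fiberwise translations has only one orbit, apart from the reductions of its finitely many finite orbits.
\end{abstract}

\maketitle

\section{Introduction}
A smooth projective variety $X$ over $\bQ$ satisfies \emph{weak weak approximation} if there is a number $p_0$ such that $X(\bQ)$ is dense in $\prod_{p>p_0}X(\bQ_p)$; see \cite[\S~3.5]{Serre}. In other words, any finite collection of solutions modulo powers of distinct large primes comes from one rational solution.

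Skorobogatov conjectured that the rational points of a K3 surface are dense in its Brauer--Manin set \cite{Skorobogatov}. The Brauer group of a K3 surface over a number field is finite modulo constants \cite{SZ}. The conjecture therefore predicts weak weak approximation for every K3 surface over $\bQ$ with a rational point.

Several weaker properties have been established. Bogomolov and Tschinkel \cite{BT} proved potential Zariski density for elliptic K3 surfaces. The Hilbert property is a consequence of weak weak approximation. It was proved for the quartic $x^4+y^4=z^4+w^4$ by Corvaja and Zannier \cite{CZHilbert}, and after a finite extension for all K3 surfaces with two elliptic fibrations by Gvirtz-Chen and Mezzedimi \cite{GM}. In the $p$-adic topology, Swinnerton-Dyer \cite{SD} found three diagonal quartics with $2$-adically dense rational points. Pannekoek \cite{Pannekoek} found examples for each given prime, and one Kummer surface which works for each prime $p\equiv3\pmod 4$ with $p>7$. In their recent study of split Kummer surfaces, Konstantinou, Navone and Spencer \cite{KNS} report that they know of no K3 surface over $\bQ$ for which $p$-adic density has been proved at all but finitely many primes.

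We obtain such surfaces, and we approximate at all large primes simultaneously.

\begin{mainthm}\label{mainthm:examples}
There exist K3 surfaces over $\bQ$ which satisfy weak weak approximation. Such surfaces are Zariski dense in an eight-dimensional subvariety of the moduli space of polarized K3 surfaces of degree four.
\end{mainthm}

The examples have equations $F_0+sF_1+s^2F_2=0$ in $\bP^2\times\bP^1$, where the $F_j$ are plane cubics through seven explicit rational points. Theorem~\ref{mainthm:examples} follows from two general results about automorphism groups.

Let $\pi:X\to\bP^1$ be an elliptic fibration on a K3 surface, defined over $\bQ$ together with its zero section. Its \emph{Mordell--Weil group} $M$ is the group of sections defined over $\bQ$. It is finitely generated and acts on $X$ by fiberwise translations. We call $\pi$ \emph{large} if all its geometric fibers are irreducible, at least one of them is nodal, and $M$ has rank at least $7$. Given the first condition, the second one means that $\pi$ is not isotrivial. Two fibrations are \emph{distinct} if their fiber classes differ.

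\begin{mainthm}\label{mainthm:transitive}
Let $X$ be a K3 surface over $\bQ$ with two distinct large fibrations $\pi_1,\pi_2$. Let $\Gamma\subset\Aut(X)$ be generated by their Mordell--Weil groups $M_1,M_2$.
\begin{enumerate}
\item The union $\Sigma$ of the finite $\Gamma$-orbits in $X(\overline\bQ)$ is finite.
\item For every sufficiently large prime $p$, the points of $X(\bF_p)$ which are not reductions of points of $\Sigma$ form a single $\Gamma$-orbit.
\end{enumerate}
\end{mainthm}

Part (1) is a by-product of the proof and is a special case of the work of Cantat and Dujardin \cite{CD}. Part (2) is an analogue for K3 surfaces of strong approximation on the Markoff surface. The latter was proved by Bourgain, Gamburd and Sarnak \cite{BGS} outside a sparse set of primes, and by Chen \cite{Chen} for all large primes. Fuchs, Litman, Silverman and Tran \cite{FLST} studied the corresponding problem on K3 surfaces of type $(2,2,2)$, and found evidence that even the existence of a large orbit requires new ideas. Our rank hypothesis excludes the general surface of that type.

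In the setting of Theorem~\ref{mainthm:transitive}, let $x_0\in X(\bQ)$ and let $D_i$ be the fiber of $\pi_i$ through $x_0$. We call $x_0$ an \emph{additive point} if the following conditions hold.
\begin{enumerate}
\item[(a)] The curves $D_1,D_2$ are cuspidal, and they are smooth and transverse at $x_0$.
\item[(b)] For $i=1,2$, the specialization $M_i\to D_i^\sm(\bQ)\simeq\bQ$ is nonzero, and $D_i$ is the only geometric fiber of $\pi_i$ on which its kernel $K_i$ acts trivially.
\end{enumerate}

\begin{mainthm}\label{mainthm:minimal}
In the setting of Theorem~\ref{mainthm:transitive}, assume that $\Sigma$ is empty and that $X$ has an additive point. Then there is a number $p_0$ such that every $\Gamma$-orbit in $\prod_{p>p_0}X(\bQ_p)$ is dense. In particular, $X$ satisfies weak weak approximation.
\end{mainthm}

These results say nothing about the real place or the primes below $p_0$, so they do not give the whole of Skorobogatov's conjecture for our surfaces. The number $7$ comes from the exponents in our estimates, and we do not expect it to be necessary.

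\begin{mainconj}
Theorem~\ref{mainthm:transitive} remains true if the ranks of $M_1$ and $M_2$ are only assumed to be positive.
\end{mainconj}

\section{Strategy and plan}
Our method is an arithmetic version of the one by which Xie and Zhao \cite{XZ} found the first Oka K3 surfaces. They attach to each genus-one fibration an additive spray, that is, a family of translations along the fibers. Two such sprays move a point in every direction on some open set $U$. They then show that holomorphic approximation holds on the whole surface as soon as every orbit meets $U$ \cite[Prop.~3.6]{XZ}. This happens when the automorphism group has no proper invariant subvariety \cite[Cor.~3.8]{XZ}.

In Section~\ref{sec:sprays} we build $p$-adic additive sprays near an additive point and prove the corresponding criterion. The set $U$ is now a product of residue discs. It is not Zariski open, so the absence of invariant subvarieties no longer shows directly that every orbit meets it. The cuspidal fibers allow us to treat the primes one at a time, from the largest to the smallest. This reduces Theorem~\ref{mainthm:minimal} to Theorem~\ref{mainthm:transitive}.

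Sections~\ref{sec:subgroups} and~\ref{sec:orbits} prove Theorem~\ref{mainthm:transitive}. As in \cite{BGS}, we pass back and forth between the fibrations. If an orbit modulo $p$ meets $m$ fibers of $\pi_1$, then on many of them it contains a coset of size $n\gg m^{7/9}$. A Stepanov-type estimate for elliptic curves shows that these cosets together meet $\gg\min(n^{4/3},p)$ fibers of $\pi_2$. Since $\frac79\cdot\frac43>1$, there is no orbit of intermediate size. This argument does not depend on the factorization of the group orders, so no sparse set of primes has to be excluded. A sieve then shows that there is only one large orbit.

Section~\ref{sec:examples} constructs the surfaces of Theorem~\ref{mainthm:examples}.

\section{Cusps, fibrations and $p$-adic sprays}\label{sec:sprays}

\subsection{Reduction modulo $p$}\label{subsec:reduction}
In this section and in Section~\ref{sec:orbits} we keep the setting of Theorem~\ref{mainthm:transitive}. Implied constants and the meaning of ``large prime'' depend only on these data. Let $d>0$ be the intersection number of a fiber of $\pi_1$ with a fiber of $\pi_2$.

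Since the fibers are irreducible, each $\pi_i$ is its own Weierstrass model. It has at most $24$ singular fibers, all nodal or cuspidal. We fix a smooth projective model of $X$ over some $\bZ[1/N]$ to which the action of the finitely generated group $\Gamma$ extends. After enlarging $N$, each $\pi_i$ extends to a Weierstrass fibration whose reduced discriminant locus is finite \'etale over $\bZ[1/N]$. For large $p$ we then have a $\Gamma$-equivariant reduction map $X(\bQ_p)\to X(\bF_p)$.

Let $\pi$ be one of the two fibrations, with Mordell--Weil group $M$ and fibers $E_t$. For $t\in\bP^1(\bF_p)$ we put
\[
H_t:=\operatorname{im}\bigl(M\to E_t^\sm(\bF_p)\bigr).
\]
The $M$-orbits in $E_t(\bF_p)$ are the cosets of $H_t$ and, if there is one, the singular point of $E_t$.

\subsection{Additive sprays}
For the rest of this section, $x_0$ is an additive point, and coordinates are chosen so that $\pi_1(x_0)=\pi_2(x_0)=0$. Let $U_p\subset X(\bQ_p)$ be the set of points with the same reduction as $x_0$. By condition (a) and Hensel's lemma, the map
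\begin{equation}\label{eq:chart}
(\pi_1,\pi_2):U_p\longrightarrow p\bZ_p\times p\bZ_p
\end{equation}
is bijective for large $p$. Choose $\tau_i\in M_i\setminus K_i$.

The next lemma rests on the structure of elliptic curves with additive reduction, for which we follow Kosters and Pannekoek \cite{KP}. Its use for $p$-adic density goes back to \cite{SD,Pannekoek}.

\begin{lem}\label{lem:spray}
Let $p$ be large and $x\in U_p$. The map $a\mapsto\tau_i^a(x)$ extends continuously from $p\bZ$ to a map $s_i(x,\cdot):p\bZ_p\to U_p$, whose image is the fiber of $\pi_i|_{U_p}$ through $x$.
\end{lem}

\begin{proof}
Write $\pi_i$ as $v^2=u^3+A(t)u+B(t)$ with $A,B\in\bZ[1/N][t]$. Since $D_i$ is cuspidal, $A(0)=B(0)=0$. Take $t=\pi_i(x)\in p\bZ_p$. Let $E^0\subset E_t(\bQ_p)$ be the group of points with nonsingular reduction, and let $E^1$ be the kernel of reduction. We claim that $E^0\simeq\bZ_p$ and $E^1=pE^0$.

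If $t=0$, then $E^0=\bG_a(\bZ_p)$ and the claim is clear. Otherwise $E_t$ is smooth, $E^1\simeq\bZ_p$ and $E^0/E^1\simeq\bF_p$ by \cite[IV.6.4, VII.2.1, VII.2.2]{Silverman}. It is then enough to show that $E^0$ is torsion-free. Let $\varpi^6=p$. The substitution $u=\varpi^2u'$, $v=\varpi^3v'$ gives a Weierstrass equation over $\bZ_p[\varpi]$. A nonzero point of $E^0$ has $|u|\geq1$, hence $|u'|>1$. Thus $E^0$ embeds in the formal group of the new equation. This group is torsion-free when $6<p-1$, by \cite[IV.6.4]{Silverman}. The claim follows.

For large $p$ the point $\tau_i(t)\in E^0$ has nonzero reduction, so it generates $E^0$ topologically. We set $s_i(x,a):=x+a\,\tau_i(t)$. The image of this map is $x+E^1$, which is the fiber of $\pi_i|_{U_p}$ through $x$.
\end{proof}

The map $s_i$ preserves $\pi_i$ and satisfies $s_i(s_i(x,a),b)=s_i(x,a+b)$. It is the $p$-adic counterpart of an additive spray in the sense of \cite{XZ}.

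\subsection{A dynamical criterion}
Let $\cP$ be a finite set of large primes. Put $X_\cP:=\prod_{p\in\cP}X(\bQ_p)$ and $U:=\prod_{p\in\cP}U_p$.

\begin{prop}\label{prop:criterion}
If every $\Gamma$-orbit in $X_\cP$ meets $U$, then every $\Gamma$-orbit is dense in $X_\cP$.
\end{prop}

\begin{proof}
Let $Z$ be the closure of an orbit, and let $(x_p)\in Z\cap U$. The integers divisible by all primes of $\cP$ are dense in $\prod_{p\in\cP}p\bZ_p$. Hence $Z$ contains $(s_i(x_p,a_p))_p$ for all choices of $a_p\in p\bZ_p$. By Lemma~\ref{lem:spray}, we can therefore change all first coordinates, or all second coordinates, in the charts \eqref{eq:chart} arbitrarily without leaving $Z$. Thus $U\subset Z$. Since $Z$ is invariant and $\Gamma U=X_\cP$, we get $Z=X_\cP$.
\end{proof}

\begin{prop}\label{prop:several}
If $\Gamma$ acts transitively on $X(\bF_p)$ for every $p\in\cP$, then every $\Gamma$-orbit in $X_\cP$ meets $U$.
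\end{prop}

\begin{proof}
By condition (b), finitely many generators of $K_i$ have no common zero in $\bP^1(\overline\bQ)$ other than $0$. The same is then true modulo every large prime.

Fix $p\in\cP$ and let $Q$ be the product of the primes $q\in\cP$ with $q>p$. The subgroup $\Lambda_i:=K_i+QM_i$ acts trivially on $D_i^\sm(\bF_q)\simeq\bF_q$ for each such $q$. In particular it fixes the reduction of $x_0$ modulo $q$.

We claim that $\Lambda_i$ and $M_i$ have the same image in $E_t^\sm(\bF_p)$ for every $t\in\bP^1(\bF_p)$. This is clear if the order of $E_t^\sm(\bF_p)$ is prime to $Q$. Otherwise the order is divisible by a prime $q>p$. Since it is at most $p+1+2\sqrt p<2p$, it equals $q$. Then $t\neq0$, because $D_i^\sm(\bF_p)$ has order $p$. So $K_i$ has nonzero image in this group of prime order, and the claim follows.

Thus $\Lambda_i$ and $M_i$ have the same orbits in $X(\bF_p)$, and $\langle\Lambda_1,\Lambda_2\rangle$ is transitive on $X(\bF_p)$. Consider a point of $X_\cP$ whose $q$-component lies in $U_q$ for all $q>p$ in $\cP$. An element of $\langle\Lambda_1,\Lambda_2\rangle$ moves its $p$-component into $U_p$ and keeps these conditions. We conclude by descending induction on $p$.
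\end{proof}

\section{Curves and finite subgroups}\label{sec:subgroups}
In this section, implied constants depend only on an integer $d\geq2$, and $p>d$. Let $E_1,E_2$ be elliptic curves over $\bF_p$. Let $f_j:E_j\to\bP^1$ be morphisms of degree $d$ over $\bF_p$ whose geometric branch loci are disjoint. We consider the curve
\[
C:=\{(x_1,x_2)\in E_1\times E_2\mid f_1(x_1)=f_2(x_2)\}.
\]
It is smooth, since at each of its points one of the $f_j$ is \'etale. Its numerical class is $d(E_1\times\mathrm{pt}+\mathrm{pt}\times E_2)$. So $C$ is ample, geometrically connected, and of genus $d^2+1$. Both projections $C\to E_j$ have degree $d$ and are separable.

Let $H_j\subset E_j(\bF_p)$ be a subgroup of index $I_j$, and let $Q_j\subset E_j(\bF_p)$ be a coset of $H_j$. We estimate
\[
J:=|C\cap(Q_1\times Q_2)|.
\]
After composing $f_j$ with a translation, we may assume in both proofs that $Q_j=H_j$.

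\subsection{Large subgroups}

\begin{lem}\label{lem:weil}
We have $I_1I_2J=p+O(I_1I_2\sqrt p)$.
\end{lem}

\begin{proof}
The Lang isogeny $\mathrm{Frob}-1$ of $E_j$ factors through an \'etale isogeny $\psi_j:E_j/H_j\to E_j$ of degree $I_j$. A geometric point $y$ of $E_j/H_j$ is $\bF_p$-rational if and only if $\psi_j(y)\in H_j$. Hence $(\psi_1\times\psi_2)^{-1}(C)$ has exactly $I_1I_2J$ rational points. This curve is smooth and ample, hence geometrically connected, and its genus is $I_1I_2d^2+1$. We conclude by Weil's bound.
\end{proof}

\subsection{Small subgroups}
For subgroups of the multiplicative group, bounds of the following kind are due to Garc\'{\i}a and Voloch \cite{GV}, Heath-Brown and Konyagin \cite{HBK}, and Corvaja and Zannier \cite{CZgcd}. The elliptic version is also suggested by Lewko's incidence theorem for lines in positive characteristic \cite{Lewko}, with the translates of $C$ in place of lines. As in \cite{HBK}, we use Stepanov's method. The nonvanishing of the auxiliary function will come from intersection theory.

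\begin{prop}\label{prop:stepanov}
If $n\geq1$ and $n\leq|H_j|\leq2n$ for $j=1,2$, then
\[
J\ll n^{2/3}+\frac{n^2}{p}.
\]
\end{prop}

\begin{proof}
Let $0<\varepsilon<1$ be sufficiently small in terms of $d$, and put
\[
\beta:=\bigl\lfloor\varepsilon\min(n^{1/3},p/n)\bigr\rfloor,\qquad q:=\beta^2.
\]
If $\beta=0$, the trivial bound $J\leq2dn$ suffices. We assume $\beta\geq1$ and prove that $J\ll n/\beta$, which gives the proposition. Note that $q\leq\beta n\leq\varepsilon p$.

We work over $\overline\bF_p$, and write $L(D)$ for the Riemann--Roch space of a divisor $D$. Let $A_j=E_j/H_j$ and $A=A_1\times A_2$. Let $\varphi:C\to A$ be the natural map, so that $J=|\varphi^{-1}(0)|$. Choose nonzero points $e_j\in A_j$ and put $\Theta=\{e_1\}\times A_2+A_1\times\{e_2\}$. Then
\[
\Theta^2=2,\qquad \dim L(3\beta\Theta)=9q,\qquad 2dn\leq\deg\varphi^*\Theta\leq4dn.
\]
Let $\partial_j$ be a nonzero invariant vector field on $A_j$, and let $\omega_j$ be the pullback to $C$ of the dual one-form. It is nonzero because $C\to E_j\to A_j$ is separable. The divisor $R=\divi(\omega_1)$ is effective of degree $2d^2$. By Riemann--Roch,
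\[
kd^2\leq\dim L(kR)\leq2kd^2\qquad(k\geq1).
\]
The derivation $\partial f=df/\omega_1$ maps $L(kR)$ into $L((k+2)R)$, and the function $u=\omega_2/\omega_1$ lies in $L(R)$.

\emph{The auxiliary function.} On $V=C\times A$ consider the derivation $\nabla=\partial+\partial_1+u\,\partial_2$. For $F\in L(qR)\otimes L(3\beta\Theta)$, put $\Phi(x)=F(x,\varphi(x))$. The chain rule gives
\begin{equation}\label{eq:chain}
(\partial^k\Phi)(x)=(\nabla^kF)(x,\varphi(x)).
\end{equation}
The function $\nabla^kF$ is a sum of products of an element of $L((q+2k)R)$ and a function on $A$ which is regular at $0$. So $(\nabla^kF)(\cdot,0)\in L(3qR)$ for $k<q$. The equations
\[
(\nabla^kF)(\cdot,0)=0,\qquad 0\leq k<q,
\]
impose at most $6q^2d^2$ linear conditions on a space of dimension at least $9q^2d^2$. We fix a nonzero solution $F$.

Let $x\in\varphi^{-1}(0)$ lie outside $R$. The vector field $\partial$ is regular and nonzero at $x$. By \eqref{eq:chain} we have $\partial^k\Phi(x)=0$ for all $k<q$. Since $q<p$, the function $\Phi$ vanishes at $x$ to order at least $q$. On the other hand $\Phi\in L(qR+3\beta\varphi^*\Theta)$. If $\Phi\neq0$, we obtain the desired bound
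\[
J\leq2d^2+\frac{2d^2q+12d\beta n}{q}\ll\frac n\beta.
\]

\emph{Nonvanishing.} Suppose for contradiction that $\Phi=0$. We also write $R,\Theta$ for their pullbacks to $V$, and put $D=qR+3\beta\Theta$. The graph $G$ of $\varphi$ is contained in a prime component $S$ of the effective divisor $\divi(F)+D$.

Every effective divisor on $V$ is nef. Indeed, a prime divisor is either a fiber $\{x\}\times A$, or has, for each given curve, a translate by $A$ which does not contain that curve. In particular $R$, $\Theta$, $S$, $D-S$ and $D-R$ are nef.

The morphism $\rho:V\to A$ given by $\rho(x,y)=y-\varphi(x)$ is smooth. Its fibers are the translates of $G$, and its relative tangent bundle is isomorphic to $\cO_V(-R)$. Differentiating local equations of $S$ along the fibers of $\rho$ gives a section $\eta$ of $\cO_S(S+R)$. It vanishes on $G$, because $G$ is a fiber of $\rho$ contained in $S$. If $\eta\neq0$, then
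\[
2dn\leq G\cdot\Theta\leq(S+R)\cdot S\cdot\Theta\leq2D^2\cdot\Theta=48d^2\beta^3\leq48d^2\varepsilon^3n.
\]
This is false for small $\varepsilon$. Hence $\eta=0$.

Suppose that $\rho(S)=A$. Then $\rho|_S$ is generically finite of degree
\[
S\cdot G\leq D\cdot G\leq2d^2q+12d\beta n\leq14d^2\varepsilon p<p.
\]
It is therefore separable, hence \'etale at a general point of $S$. This contradicts $\eta=0$.

Thus $S=\rho^{-1}(Y)$ for an irreducible curve $Y\subset A$. Let $Y'$ be the pullback of $Y$ to $E_1\times E_2$. Since $-1$ acts trivially on numerical classes of divisors on $A$,
\[
S\cdot(C\times\{0\})=Y'\cdot C
=d|H_1|\,Y\cdot(A_1\times\mathrm{pt})+d|H_2|\,Y\cdot(\mathrm{pt}\times A_2)\geq dn.
\]
But $S\cdot(C\times\{0\})\leq D\cdot(C\times\{0\})=2d^2q\leq2d^2\varepsilon^2n$. This is again false for small $\varepsilon$.
\end{proof}

\section{Orbits modulo $p$}\label{sec:orbits}
We return to the notation of \S~\ref{subsec:reduction}. Throughout this section $p$ is a large prime.

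\subsection{Orbits in one fiber}
Here $\pi$ is either of the two fibrations. The first lemma is a geometric form of a counting argument of Gupta and Murty \cite{GuptaMurty}.

\begin{lem}\label{lem:small}
For every $y>0$, the number of $t\in\bP^1(\bF_p)$ with $|H_t|\leq y$ is $O(y^{9/7})$.
\end{lem}

\begin{proof}
We may assume $y\geq1$. Choose independent sections $\sigma_1,\ldots,\sigma_7\in M$. There are more than $y$ combinations $\sum k_j\sigma_j$ with integers $0\leq k_j\leq y^{1/7}$. If $|H_t|\leq y$, two of them agree at $t$. So $t$ is a zero modulo $p$ of one of the $O(y)$ nonzero sections $\sigma=\sum k_j\sigma_j$ with $|k_j|\leq y^{1/7}$.

Let $o$ be the zero section. As all fibers are irreducible, the height pairing satisfies $\langle\sigma,\sigma\rangle=4+2(\sigma\cdot o)$ by \cite[Th.~8.6]{Shioda}. Hence $0\leq\sigma\cdot o\ll y^{2/7}$. Intersection numbers are preserved by reduction and $o^2=-2$. The reductions of $\sigma$ and $o$ are therefore distinct curves, and they meet in $O(y^{2/7})$ points.
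\end{proof}

The next lemma follows Hooley's approach to Artin's conjecture, in the form used for elliptic curves in \cite{GuptaMurty} and over function fields by Hall and Voloch \cite{HV}.

\begin{lem}\label{lem:full}
There is a constant $c_0>0$ such that, for large $p$, at least $c_0p$ points $t\in\bP^1(\bF_p)$ have $E_t$ smooth and $H_t=E_t(\bF_p)$.
\end{lem}

\begin{proof}
\emph{Monodromy.} Let $B\subset\bP^1$ be the set of regular values of $\pi$. Over $\mathbb C$, the monodromy group has finite index in $\SL_2(\bZ)$, and the $j$-map factors through its modular curve (see \cite{BTmonodromy}). The poles of $j$ come from the nodal fibers and are simple. So every cusp of this modular curve has width one. The image of the monodromy group in $\PSL_2(\bZ)$ thus contains all conjugates of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and is the whole group. Any lift of an involution of $\PSL_2(\bZ)$ has square $-1$. Hence the monodromy group is $\SL_2(\bZ)$.

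Fix $\sigma\in M$ of infinite order. For a prime $\ell$, the sets $T_\ell(t)=\{z\in E_t\mid\ell z=\sigma(t)\}$ are affine planes over $\bF_\ell$, and they form a finite \'etale cover of $B$. Its geometric monodromy group $G_\ell$ consists of affine maps and has linear part $\SL_2(\bF_\ell)$. It therefore contains all translations or no nonzero one. In the second case, for odd $\ell$, the element with linear part $-1$ is central, and its unique fixed point is fixed by $G_\ell$. Then $\sigma$ is divisible by $\ell$ in the finitely generated group of geometric sections. Consequently $G_\ell=\bF_\ell^2\rtimes\SL_2(\bF_\ell)$ for all $\ell$ greater than some $\ell_0$.

The complement of $B$ is \'etale over $\bZ_p$. By Abhyankar's lemma and Grothendieck's specialization theorem \cite[Exp.~XIII, \S~2]{SGA1}, a finite \'etale cover of $B$ over $\bZ_p$ is tamely ramified along this complement, and has the same geometric monodromy group in characteristics $0$ and $p$. This applies to the covers above for $\ell\neq p$, and to the $m$-torsion for $p\nmid m$.

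\emph{Small primes.} Fix $L\geq\max(\ell_0,3)$ and let $m$ be the product of the primes $\ell\leq L$. We apply the Chebotarev theorem for function fields \cite[Prop.~6.4.8]{FJ} to the $m$-torsion cover, whose genus is bounded in terms of $m$ by tameness. As $p\to\infty$, the Frobenius classes at the points of $B(\bF_p)$ equidistribute among the matrices modulo $m$ of determinant $p$.

A prime $\ell\leq L$ divides $|E_t(\bF_p)|$ exactly when Frobenius has eigenvalue $1$ modulo $\ell$. Among the matrices over $\bF_\ell$ with a given nonzero determinant, the proportion with eigenvalue $1$ is $2/3$ for $\ell=2$, and at most $1/(\ell-1)$ for odd $\ell$. By Mertens' theorem there is an absolute constant $c_1>0$ such that, for $p$ large in terms of $L$, at least $c_1p/\log L$ points $t\in B(\bF_p)$ have $|E_t(\bF_p)|$ prime to $m$.

\emph{Intermediate primes.} Let $L<\ell\leq p^{0.23}$. Let $Y_\ell\to B$ be the cover over $\bF_p$ whose fiber at $t$ is the set of nonconstant affine functions $T_\ell(t)\to\bF_\ell$. The group $G_\ell$ acts transitively on this set of $\ell^3-\ell$ elements. So $Y_\ell$ is geometrically connected, and by tameness its genus is $O(\ell^3)$. Weil's bound gives $|Y_\ell(\bF_p)|\ll p+\ell^3\sqrt p$.

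Let $t\in B(\bF_p)$ be such that $\ell$ divides the index of $H_t$. Then some nonzero homomorphism $E_t(\bF_p)\to\bF_\ell$ kills $\sigma(t)$. Write $\phi$ for Frobenius and choose $z_0\in T_\ell(t)$. The Kummer isomorphism
\[
E_t(\bF_p)/\ell E_t(\bF_p)\simeq E_t[\ell]/(\phi-1)E_t[\ell]
\]
sends $\sigma(t)$ to $\phi(z_0)-z_0$. We thus obtain a nonzero $\phi$-invariant linear form $\lambda$ on $E_t[\ell]$ with $\lambda(\phi(z_0)-z_0)=0$. The $\ell(\ell-1)$ functions $z\mapsto a\lambda(z-z_0)+b$ with $a\neq0$ are $\phi$-invariant, so they are rational points of $Y_\ell$ above $t$. The number of such $t$ is therefore $O(p/\ell^2+\ell\sqrt p)$. The sum over $\ell$ is $O(p/L+p^{0.96})$, with a constant independent of $L$.

\emph{Large primes.} If the index of $H_t$ has a prime factor greater than $p^{0.23}$, then $|H_t|\leq2p^{0.77}$. By Lemma~\ref{lem:small} this happens for $O(p^{0.99})$ values of $t$.

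Altogether the index is $1$ for at least $c_1p/\log L-O(p/L+p^{0.99})$ points of $B(\bF_p)$. It remains to fix $L$ sufficiently large.
\end{proof}

\subsection{Growth of orbits}
Let $E_t$ now denote the fibers of $\pi_1$ modulo $p$. We call two smooth fibers \emph{independent} if the restrictions of $\pi_2$ to them have disjoint branch loci. Section~\ref{sec:subgroups} applies to any two independent fibers.

\begin{lem}\label{lem:independent}
Any set of $k$ smooth fibers of $\pi_1$ contains $\gg k$ pairwise independent ones.
\end{lem}

\begin{proof}
The map $\pi_2|_{E_t}$ is separable of degree $d$, so it has at most $2d$ branch values. Suppose that $s$ is one of them. Then $E_t$ passes through the singular point of $\pi_2^{-1}(s)$, or through a ramification point of $\pi_1$ on this curve. The curve $\pi_2^{-1}(s)$ is integral of arithmetic genus one. So for given $s$ there are at most $2d+1$ such $t$. Each smooth fiber is thus independent of all but at most $2d(2d+1)$ others, and a greedy choice proves the lemma.
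\end{proof}

\begin{prop}\label{prop:dichotomy}
There is a constant $m_0$ with the following property. For large $p$, every $\Gamma$-orbit $\Omega\subset X(\bF_p)$ satisfies either $|\Omega|\leq dm_0^2$, or
\begin{equation}\label{eq:almost-all}
|\pi_i(\Omega)|=p+O(p^{17/18})\qquad\text{for }i=1,2.
\end{equation}
\end{prop}

\begin{proof}
By symmetry we may assume that $m:=|\pi_1(\Omega)|\geq|\pi_2(\Omega)|$. A fiber of $\pi_1$ and a fiber of $\pi_2$ have at most $d$ common points, so $|\Omega|\leq dm^2$. We suppose that $m>m_0$, where $m_0$ is a large constant.

For each $t\in\pi_1(\Omega)$ with $E_t$ smooth, choose a coset $Q_t$ of $H_t$ contained in $\Omega$. For $s\in\bP^1(\bF_p)$ let
\[
\nu_t(s):=|Q_t\cap\pi_2^{-1}(s)|.
\]
The function $\nu_t$ is supported on $\pi_2(\Omega)$, is bounded by $d$, and has sum $|H_t|$. In particular $|H_t|\leq dm$.

We first show that $m\gg p$. By Lemma~\ref{lem:small}, at least $m/2$ points $t\in\pi_1(\Omega)$ have $E_t$ smooth and $|H_t|\gg m^{7/9}$. A dyadic decomposition and Lemma~\ref{lem:independent} give a number $n\geq1$ and a set $T$ of such points, with pairwise independent fibers, such that
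\[
n\gg m^{7/9},\qquad |T|\gg m/\log m,\qquad n\leq|H_t|\leq2n\quad(t\in T).
\]
For distinct $t,t'\in T$, Proposition~\ref{prop:stepanov} gives $\sum_s\nu_t(s)\nu_{t'}(s)\ll n^{2/3}+n^2/p$. By the Cauchy--Schwarz inequality,
\[
|T|^2n^2\leq m\sum_s\Bigl(\sum_{t\in T}\nu_t(s)\Bigr)^2
\ll m\Bigl(|T|n+|T|^2n^{2/3}+|T|^2\frac{n^2}{p}\Bigr).
\]
Dividing by $|T|^2n^2$, we get
\[
1\ll m^{-7/9}\log m+m^{-1/27}+\frac mp.
\]
If $m_0$ is large enough, this forces $m\gg p$.

We now use only that $|\pi_1(\Omega)|\gg p$. Lemmas~\ref{lem:small} and~\ref{lem:independent} give a new set $T\subset\pi_1(\Omega)$ with $|T|\gg p$, whose fibers are smooth and pairwise independent, and such that $H_t$ has index $I_t\ll p^{2/9}$ for all $t\in T$. Put
\[
w:=\frac1{|T|}\sum_{t\in T}I_t\nu_t.
\]
Hasse's bound gives $\sum_sw(s)=p+O(\sqrt p)$. We have $\sum_sI_t^2\nu_t(s)^2\ll p^{11/9}$. For $t\neq t'$, Lemma~\ref{lem:weil} gives
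\[
\sum_sI_tI_{t'}\nu_t(s)\nu_{t'}(s)=p+O(p^{17/18}).
\]
Hence $\sum_sw(s)^2=p+O(p^{17/18})$, and so $\sum_s(w(s)-1)^2\ll p^{17/18}$. Since $w$ vanishes outside $\pi_2(\Omega)$, this proves \eqref{eq:almost-all} for $i=2$. In particular $|\pi_2(\Omega)|\geq p/2$. The same argument with the fibrations exchanged proves \eqref{eq:almost-all} for $i=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:transitive}]
Put $N_0=dm_0^2$. Consider two orbits in $X(\bF_p)$, each with more than $N_0$ points. By \eqref{eq:almost-all} and Lemma~\ref{lem:full}, for large $p$ they both meet some fiber $E_t(\bF_p)$ on which $M_1$ acts transitively. Hence they are equal.

Let $\Gamma'$ be the intersection of all subgroups of index at most $N_0$ in $\Gamma$. Since $\Gamma$ is finitely generated, $\Gamma'$ has finite index. It fixes pointwise every orbit with at most $N_0$ points. It also contains a nonzero element of each $M_i$, and the fixed points of such an element lie in finitely many fibers of $\pi_i$. So the fixed locus $\Sigma'$ of $\Gamma'$ in $X(\overline\bQ)$ is finite, and $\Sigma'\subset\Sigma$.

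Conversely, take a finite orbit in $X(\overline\bQ)$. Reduce it modulo a sufficiently large prime which splits completely in the field of definition of its points. We obtain an orbit of the same size in $X(\bF_p)$, which cannot satisfy \eqref{eq:almost-all}. So it has at most $N_0$ points. Thus $\Sigma=\Sigma'$, which proves (1).

The fixed locus of $\Gamma'$ in the model of $X$ over $\bZ[1/N]$ is a closed subscheme, and it has only finitely many vertical components. For large $p$ its points in characteristic $p$ are therefore the reductions of the points of $\Sigma$. They form an invariant set. Every other point of $X(\bF_p)$ has an orbit with more than $N_0$ points. Such points exist, because the zero section has $p+1$ points. The first paragraph now gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:minimal}]
Since $\Sigma$ is empty, $\Gamma$ is transitive on $X(\bF_p)$ for all large $p$ by Theorem~\ref{mainthm:transitive}. By Propositions~\ref{prop:several} and~\ref{prop:criterion}, there is a number $p_0$ such that every orbit is dense in $X_\cP$, for every finite set $\cP$ of primes greater than $p_0$. This is the first assertion. The second one follows because the orbit of $x_0$ consists of rational points.
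\end{proof}

\section{Cubics through seven points}\label{sec:examples}

\subsection{Construction}
Let $C_0\subset\bP^2$ be the cuspidal cubic with affine equation $F_0=y-x^3=0$. Its smooth locus is parametrized by $P(a)=(a,a^3)$, and this parametrization identifies $\Pic^0(C_0)$ with $\bG_a$. Three distinct points $P(a)$ lie on a line, or six on a conic, exactly when their parameters have sum zero.

Choose positive integers $a_1,\ldots,a_7$ and a nonzero $\delta\in5\bZ$ with
\begin{equation}\label{eq:parameters}
(a_1,a_2,a_3,a_7)\equiv(1,2,3,4)\pmod5,\qquad a_{j+3}=a_j+\delta\quad(j=1,2,3).
\end{equation}
For example, one can take $(1,2,3,6,7,8,4)$. The points $P_j=P(a_j)$ are distinct, and they are in general position because the $a_j$ are positive. Their blow-up $S$ is a del Pezzo surface of degree two.

We recall some classical facts from \cite[Ch.~6 and~8]{Dolgachev}. The net of cubics through the $P_j$ defines a double cover $\kappa:S\to\bP^2$ branched over a smooth quartic $\Delta$. The preimage of a line is reducible if the line is a bitangent of $\Delta$, and cuspidal if it is an ordinary inflection line. We call these finitely many lines \emph{special}. The preimage of any other line is smooth, or irreducible with one node. An irreducible preimage maps isomorphically onto a plane cubic which is smooth at the $P_j$.

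Choose distinct $b,b'\in\bQ$, different from the $a_j$, with $b+b'+\sum a_j=0$. Every polynomial in $x$ of degree nine without a term in $x^8$ is the restriction of a cubic to $C_0$. So there is a cubic $F_1$ over $\bQ$ with
\[
F_1(x,x^3)=(x-b)(x-b')\prod_{j=1}^7(x-a_j).
\]
Complete $F_0,F_1$ to a basis $F_0,F_1,F_2$ of the net over $\bQ$, and view the $F_j$ as coordinates on the target of $\kappa$. The point $w=\{F_0=F_1=0\}$ has the two preimages $P(b)$ and $P(b')$, so $w\notin\Delta$.

Let $\mathcal Q$ be the smooth conic $F_1^2=4F_0F_2$. It is tangent to the line $F_0=0$ at $w$. As $F_2$ varies, $\mathcal Q$ runs through an open subset of a three-dimensional linear system whose only base point is $w$. By Bertini's theorem, for $F_2$ in a nonempty Zariski-open set, $\mathcal Q$ is transverse to $\Delta$ and to every special line other than $F_0=0$. We take any $F_2$ over $\bQ$ in this set.

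The map $(s,t)\mapsto(st:-s-t:1)$ is a double cover $\bP^1\times\bP^1\to\bP^2$ branched over $\mathcal Q$. We define
\[
X:=S\times_{\bP^2}(\bP^1\times\bP^1).
\]
By transversality, $X\to\bP^1\times\bP^1$ is a double cover with smooth branch curve of bidegree $(4,4)$. So $X$ is a K3 surface. Let $\pi_1=s$ and $\pi_2=t$. The involution $\iota$ of $X$ over $S$ exchanges these two fibrations.

\begin{lem}\label{lem:large}
The fibrations $\pi_1,\pi_2$ are distinct and large.
\end{lem}

\begin{proof}
Their fibers have intersection number $2$, so they are distinct. By symmetry it suffices to consider $\pi_1$. The line $\{s\}\times\bP^1$ maps isomorphically onto a tangent line of $\mathcal Q$. Hence the fiber $\pi_1^{-1}(s)$ is isomorphic to the preimage of that tangent line in $S$, namely
\[
C_s:=\{F_0+sF_1+s^2F_2=0\}.
\]
For $s\neq0$ the tangent line is not special, so $C_s$ is smooth or irreducible nodal. Since $X$ has Euler characteristic $24$, there are $22$ nodal fibers.

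The exceptional curves of $S$ pull back to sections defined over $\bQ$, and we take the first one as zero section. The orthogonal complement of the canonical class in $\Pic(S)$ is negative definite of rank $7$, and so is its pullback to $X$. The kernel of the restriction from $\Pic(X)$ to the generic fiber is generated by the fiber class, which is isotropic. Therefore this lattice of rank $7$ embeds in $M_1$.
\end{proof}

In this way a combination $\sum k_jP_j$ of degree zero defines an element of $M_1$. Its value at $s$ is the class of the same divisor in $\Pic^0(C_s)\simeq C_s^\sm$.

\subsection{The additive point}

\begin{lem}\label{lem:additive}
The point $x_0=(P(b),(0,0))\in X(\bQ)$ is additive.
\end{lem}

\begin{proof}
Both fibers through $x_0$ are isomorphic to $C_0$. As $w\notin\Delta$, the map $(\pi_1,\pi_2)$ is \'etale at $x_0$. This gives condition (a). Since $\iota$ fixes $x_0$, it is enough to check condition (b) for $i=1$.

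The class $P_2-P_1$ specializes on $C_0$ to $a_2-a_1\neq0$. By \eqref{eq:parameters}, the kernel $K_1$ contains the three classes
\[
P_j+P_{k+3}-P_k-P_{j+3},\qquad 1\leq j<k\leq3.
\]
Suppose that they vanish on $C_s$. The two lines $P_jP_{k+3}$ and $P_kP_{j+3}$ meet the cubic $C_s$ in third points which are smooth and linearly equivalent, hence equal. So $C_s$ contains the intersection point of these two lines, which is $P(-a_j-a_{k+3})$. The three parameters $-a_j-a_{k+3}$ are distinct and negative. Thus $C_s$ and $C_0$ have ten points in common, and $s=0$ by B\'ezout's theorem.
\end{proof}

\subsection{Finite orbits}

\begin{lem}\label{lem:no-finite}
The group $\Gamma$ has no finite orbit in $X(\overline\bQ)$.
\end{lem}

\begin{proof}
The differential of the double cover $(\pi_1,\pi_2)$ is nowhere zero. So every point of $X$ is a smooth point of at least one of its two fibers. By symmetry it suffices to show that, on each cubic $C=C_s$ with $s\in\bP^1(\overline\bQ)$, one of the classes $P_{j+3}-P_j$ with $j\leq3$ has infinite order. If $C$ is cuspidal this is clear, since $\Pic^0(C)=\bG_a$.

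Assume that $C$ is smooth or nodal. Choose a finite extension of $\bQ_5$ over which $C$ is defined, with ring of integers $\cO$. A primitive equation of $C$ defines a model $\mathcal C\subset\bP^2_\cO$. By \eqref{eq:parameters}, the reductions of $P_1,P_2,P_3,P_7$ are four distinct points, and no three of them are collinear. The only cubic which is singular at the first three is the triangle through them, and this triangle misses the fourth. Hence, for some $j\leq3$, the special fiber of $\mathcal C$ is smooth at the reduction of $P_j$.

The points $P_j$ and $P_{j+3}$ are then sections of the smooth locus $\mathcal C^\sm$, and they agree modulo $5$. Let $\mathcal N$ be the N\'eron model of $\Pic^0(C)$, which is locally of finite type in the nodal case \cite[Ch.~1 and~10]{BLR}. By the N\'eron mapping property, $P\mapsto P-P_j$ extends to a morphism $\mathcal C^\sm\to\mathcal N$. The nonzero class $P_{j+3}-P_j$ therefore lies in the kernel of $\mathcal N(\cO)\to\mathcal N(\cO/5\cO)$. The formal logarithm identifies this kernel with $5\cO$ by \cite[IV.6.4]{Silverman}, so it is torsion-free.
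\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:examples}]
By Lemmas~\ref{lem:large}, \ref{lem:additive} and~\ref{lem:no-finite}, Theorem~\ref{mainthm:minimal} applies to every surface $X$ constructed above. So all these surfaces satisfy weak weak approximation.

It remains to count moduli. The construction makes sense for general complex parameters. It depends on the point $(a_1:a_2:a_3:a_7:\delta:b)\in\bP^5$ and on the conic $\mathcal Q$, which moves in a three-dimensional linear system. The parameter space is thus irreducible of dimension eight, and our rational choices are Zariski dense in it.

We polarize $X$ by the sum of the two fiber classes, which is ample of degree four. Its complete linear system recovers the cover $X\to\bP^1\times\bP^1$. A polarized K3 surface has a finite automorphism group, so there are finitely many possibilities for $\iota$. The involution $\iota$ determines $S=X/\iota$ and the branch curve $\kappa^{-1}(\mathcal Q)$. The surface $S$ has finitely many blow-down structures and finitely many cuspidal anticanonical curves. Finally, the projective automorphisms of $C_0$ only rescale the parameter $a$, and $P(b)$ lies over the point where $\mathcal Q$ touches $\kappa(C_0)$. Hence the map from the parameter space to the moduli space has finite fibers, and the closure of its image has dimension eight.
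\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. \textbf{4} (2000), 351--368.

\bibitem{BTmonodromy} F.~Bogomolov and Yu.~Tschinkel, \emph{Monodromy of elliptic surfaces}, in Galois groups and fundamental groups, MSRI Publ. 41, Cambridge Univ. Press, 2003.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BGS} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff surfaces and strong approximation: 1}, arXiv:1607.01530.

\bibitem{CD} S.~Cantat and R.~Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, arXiv:2012.01762.

\bibitem{Chen} W.~Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. \textbf{199} (2024), 301--443.

\bibitem{CZgcd} P.~Corvaja and U.~Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. \textbf{15} (2013), 1927--1942.

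\bibitem{CZHilbert} P.~Corvaja and U.~Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. \textbf{286} (2017), 579--602.

\bibitem{Dolgachev} I.~Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge Univ. Press, 2012.

\bibitem{FJ} M.~Fried and M.~Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem{FLST} E.~Fuchs, M.~Litman, J.~H.~Silverman and A.~Tran, \emph{Orbits on K3 surfaces of Markoff type}, arXiv:2201.12588.

\bibitem{GV} A.~Garc\'{\i}a and J.~F.~Voloch, \emph{Fermat curves over finite fields}, J. Number Theory \textbf{30} (1988), 345--356.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GuptaMurty} R.~Gupta and M.~R.~Murty, \emph{Primitive points on elliptic curves}, Compositio Math. \textbf{58} (1986), 13--44.

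\bibitem{GM} D.~Gvirtz-Chen and G.~Mezzedimi, \emph{Non-thin rational points for elliptic K3 surfaces}, arXiv:2404.06844.

\bibitem{HV} C.~Hall and J.~F.~Voloch, \emph{Towards Lang--Trotter for elliptic curves over function fields}, Pure Appl. Math. Q. \textbf{2} (2006), 163--178.

\bibitem{HBK} D.~R.~Heath-Brown and S.~Konyagin, \emph{New bounds for Gauss sums derived from $k$th powers, and for Heilbronn's exponential sum}, Q. J. Math. \textbf{51} (2000), 221--235.

\bibitem{KNS} A.~Konstantinou, G.~Navone and H.~Spencer, \emph{On the $p$-adic density of rational points on split Kummer surfaces}, arXiv:2612.02165.

\bibitem{KP} M.~Kosters and R.~Pannekoek, \emph{On the structure of elliptic curves over finite extensions of $\bQ_p$ with additive reduction}, arXiv:1703.07888.

\bibitem{Lewko} M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{Pannekoek} R.~Pannekoek, \emph{On $p$-adic density of rational points on K3 surfaces}, arXiv:1301.7281.

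\bibitem{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, 2nd ed., A~K~Peters, 2008.

\bibitem{Shioda} T.~Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli \textbf{39} (1990), 211--240.

\bibitem{Silverman} J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{Skorobogatov} A.~N.~Skorobogatov, \emph{Diagonal quartic surfaces}, Oberwolfach Report 33/2009.

\bibitem{SZ} A.~N.~Skorobogatov and Yu.~G.~Zarhin, \emph{A finiteness theorem for the Brauer group of abelian varieties and K3 surfaces}, J. Algebraic Geom. \textbf{17} (2008), 481--502.

\bibitem{SD} P.~Swinnerton-Dyer, \emph{Density of rational points on certain surfaces}, Algebra Number Theory \textbf{7} (2013), 835--851.

\bibitem{XZ} S.-Y.~Xie and S.~Zhao, \emph{Periods of Oka K3 surfaces are dense}, arXiv:2608.24392.

\end{thebibliography}

\end{document}
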